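\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\LE}{\mathrm{LE}}

\title{\textbf{\normalsize RANDOM INTERLACEMENTS AS A LOCAL FUNCTION OF THE FREE FIELD}}
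\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that random interlacements on $\Z^d$, $d\ge3$, are, up to a small error in total
variation, a finite range model in a Gaussian environment. For each $M$ we construct a
translation equivariant map of range $3M$, acting on a real field and i.i.d.\ noise. Applied to
the Gaussian free field shifted by $\sqrt{2u}$, it reproduces the interlacement at level $u$ in
boxes of radius $M^{1+c}$. The comparison uses neither sprinkling nor obstacles and concerns
arbitrary events, so it holds at the critical level $u_*$ of the vacant set. Through it,
interlacements inherit the finite range decomposition of the free field. As an application we
prove a form of the extended Harris criterion of Weinrib and Halperin: a monotone event in a box
of radius $R$ is asymptotically independent of a surrounding annulus if and only if the derivative
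of its probability in $u$ is $o(R^{(d-2)/2})$.
\end{abstract}

\section{Introduction}

The interlacement set $\mathcal I^u$ at level $u>0$, introduced in \cite{Sz10}, is the trace of a
Poisson cloud of bi-infinite simple random walk trajectories on $\Z^d$, $d\ge 3$. Its law is
determined by $\P[\mathcal I^u\cap K=\emptyset]=e^{-u\capa(K)}$ for finite $K$. The vacant set
$\mathcal V^u=\Z^d\setminus\mathcal I^u$ has a percolation transition at a level
$u_*\in(0,\infty)$, which is known to be sharp \cite{DGRST-I}. The main difficulty in studying
this transition is that correlations decay only like the Green's function
$g(x,y)\asymp|x-y|^{2-d}$.

Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} address this by comparing
$\mathcal I^u$ with clouds of walks of finite length $L$. Their couplings reach far beyond the
diffusive scale $\sqrt L$, at two costs. The level has to be changed slightly
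(\emph{sprinkling}), and one inclusion is lost on a set of \emph{obstacles} in which short walks
are glued together. Because of the sprinkling, these couplings do not describe the model at
$u_*$. The same goes for the decoupling inequalities of \cite{PT}, while the unsprinkled bounds of
\cite{Sz10,BGP} concern distant sets. In \cite[\S1.5]{DGRST} this is contrasted with the Gaussian
free field, which is a sum of a finite range field and a smooth remainder, and it is pointed out
that interlacements lack a tool of this kind.

Our purpose is to provide one. A finite range model alone cannot approximate $\mathcal I^u$
without sprinkling, see Remark~\ref{R:nec}, so some long range object has to be kept. We show that
a Gaussian field is enough.

\subsection{A coupling without sprinkling}
It is convenient to record multiplicities. For an edge $e$, let $N^u_e$ be the number of times
that $e$ is crossed, in either direction, by the trajectories at level $u$. Thus $\mathcal I^u$
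consists of the endpoints of the edges with $N^u_e>0$. Let $B_R=[-R,R]^d\cap\Z^d$, let $E(K)$ be
the set of edges with both endpoints in $K$, and let $d_R(\cdot,\cdot)$ denote the total variation
distance between the laws of two fields restricted to the vertices and edges of $B_R$.

Let $\varphi$ be the centered Gaussian field with covariance $g$, and let $U=(U_x)_{x\in\Z^d}$ be
i.i.d.\ uniform variables on $[0,1]$, independent of $\varphi$. For each integer $M\ge100$ we
construct in \S\ref{s:map} an explicit map
\[
F_M:\R^{\Z^d}\times[0,1]^{\Z^d}\to\{0,1,2,\dots\}^{E(\Z^d)} .
\]
It commutes with translations, does not depend on $u$, and has \emph{range} $3M$: its value at $e$
depends only on the coordinates within distance $3M$ of $e$. We set
\begin{equation}\label{e:model}
\cN^{u,M}=F_M\big(\varphi+\sqrt{2u},\,U\big),\qquad
\kappa=\begin{cases}1,&d=3,\\2,&d\ge4.\end{cases}
\end{equation}

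\begin{theorem}\label{T:TV}
For all $u>0$ and $\delta\in(0,1)$ there is $C=C(d,u,\delta)$ such that, for all $R\ge M\ge100$,
\begin{equation}\label{e:TV}
d_R\big(N^u,\cN^{u,M}\big)\le C\,(R/M)^{d/2}\,M^{-\kappa/2+\delta}.
\end{equation}
\end{theorem}

For small $\delta$ the right-hand side tends to zero when $R\le M^{\gamma}$ with
$\gamma<1+\kappa/d$. For example, on $\Z^3$ the critical vacant set in $B_R$ coincides with high
probability with a function of range $R^{0.76}$ of the free field and independent noise. In much
larger boxes, a very small sprinkling is enough.

\begin{theorem}\label{T:spr}
For all $u>0$ and $\delta\in(0,1)$ there are $c,C$, depending on $d,u,\delta$, such that the
following holds. For $R\ge M\ge100$ and $\varepsilon=M^{-\kappa+\delta}$, there is a coupling
$\mathbb Q$ with
\begin{equation}\label{e:spr}
\mathbb Q\big[N^u_e\le\cN^{u,M}_e\le N^{u+\varepsilon}_e\text{ for all }e\in E(B_R)\big]
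\ge1-CR^de^{-M^c}.
\end{equation}
\end{theorem}

The density of the interlacement in a box of radius $M$ fluctuates by $M^{-(d-2)/2}$. For $d\le5$
the sprinkling in \eqref{e:spr} is polynomially smaller than this, and for $d=3,4$ it is
essentially its square.

\subsection{A finite range model in a Gaussian environment}
By \cite{BGM,Bau}, one can write $\varphi=\varphi^M+\chi^M$ as a sum of independent stationary
centered Gaussian fields, where the covariance of $\varphi^M$ vanishes beyond distance $M$, and
\[
\Var(\chi^M_x)\le CM^{2-d},\qquad \Var(\chi^M_x-\chi^M_y)\le CM^{-d}|x-y|^2 .
\]
Inserting this into \eqref{e:model} gives the announced decomposition.

\begin{corollary}\label{C:dec}
Theorems~\ref{T:TV} and~\ref{T:spr} hold with
$\cN^{u,M}=F_M\big(\varphi^M+(\sqrt{2u}+\chi^M),U\big)$. Conditionally on $\chi^M$, the
restrictions of this field to sets at mutual distance larger than $7M$ are independent.
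\end{corollary}

In words, $a\mapsto F_M(\varphi^M+a,U)$ is a one-parameter family of stationary finite range
models. One recovers the interlacement by replacing the constant $a=\sqrt{2u}$ with the slowly
varying Gaussian profile $\sqrt{2u}+\chi^M$.

\subsection{The extended Harris criterion}
Short range models whose parameter carries correlated Gaussian disorder are the setting of Weinrib
and Halperin \cite{WH,Wei}. For correlations of order $|x-y|^{2-d}$, they predict that the disorder
is irrelevant at criticality when the correlation length exponent satisfies $\nu>2/(d-2)$, and
that $\nu=2/(d-2)$ otherwise. The vacant set is expected to be in the second case for $d<6$, see
\cite{CDPR}. Since $R^{1/\nu}$ should be the order of the derivative of a crossing probability at
scale $R$, irrelevance corresponds to this derivative being $o(R^{(d-2)/2})$.

We prove that this condition characterizes asymptotic independence, with no assumption on the
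existence of exponents. Fix $1<\lambda<\lambda'$. For each $R$, let $A_R$ be an increasing or
decreasing event depending on the edges in $E(B_R)$. Set $p_R(u)=\P[N^u\in A_R]$ and
\[
\alpha_R(u)=\sup_{A'}\big|\P[N^u\in A_R\cap A']-\P[N^u\in A_R]\,\P[N^u\in A']\big|,
\]
where $A'$ ranges over all events, monotone or not, that depend on
$E(B_{\lambda'R}\setminus B_{\lambda R})$.

\begin{theorem}\label{T:Harris}
For every $u>0$, and along any sequence $R\to\infty$,
\begin{equation}\label{e:Harris}
\alpha_R(u)\to0\quad\Longleftrightarrow\quad R^{-(d-2)/2}\,p_R'(u)\to0 .
\end{equation}
\end{theorem}

One always has $|p_R'(u)|\le CR^{(d-2)/2}$, see \eqref{e:Russo}. Theorem~\ref{T:Harris} thus says
that a monotone event feels the long range dependence exactly when it saturates this bound. It
applies in particular to crossing events of $\mathcal V^{u_*}$, in every dimension $d\ge3$.

\subsection{Method and earlier work}
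The isomorphism theorems of Le Jan \cite{LJ} and Sznitman \cite{Sz12} identify
$\frac12(\varphi+\sqrt{2u})^2$ with the occupation field of the interlacement together with an
independent loop soup. By work of Lupu \cite{Lu}, Werner \cite{We}, Lupu and Werner \cite{LW} and
Lupu, Sabot and Tarr\`es \cite{LST}, the paths can be recovered from the field: one samples a
random current and pairs its edges at random at each vertex. This known inversion is our starting
point. It fails to be local for two reasons.

First, the current is conditioned to have even degree everywhere. Following Grimmett and Janson
\cite{GJ}, its odd part is a uniform even subgraph of a percolation configuration built locally
from the field. We show that this subgraph can be generated by tossing coins for short cycles only.
Related constructions and locality properties of uniform even subgraphs appear in \cite{ARS,HKK}.

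Second, the loops must be discarded, and a long loop cannot be told locally from an infinite
trajectory. We discard only the short ones and show that the remaining ones are invisible in total
variation. Indeed, interlacement trajectories contain long loops of their own. Given a suitable
loop-erased skeleton, these form a Poisson process of much higher intensity, whose fluctuations
absorb the surplus.

\subsection{Outlook}
The central open question about $u_*$ is whether $\mathcal V^{u_*}$ percolates, and we do not
answer it. For Bernoulli percolation the corresponding problem was solved recently, see
\cite{KN,WY,Fe}, using inequalities whose proofs rely on independence. Theorem~\ref{T:TV} turns
finite-size questions about $\mathcal V^{u_*}$ into questions about a local function of the free
field, but we do not know how to extend those inequalities to such functions. Note also that $F_M$
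is not monotone in the field. When monotonicity is needed, as in Section~\ref{s:Harris}, we return
to the interlacement by means of \eqref{e:TV}.

\subsection{Organization}
Section~\ref{s:not} collects notation and known facts. In Section~\ref{s:local} we define $F_M$ and
show that it produces the interlacement together with the long loops of a loop soup. In
Section~\ref{s:loops} these loops are absorbed, which proves Theorems~\ref{T:TV} and~\ref{T:spr}.
Section~\ref{s:Harris} contains the proof of Theorem~\ref{T:Harris}.

Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d$, $u$, $\delta$,
$\lambda$, $\lambda'$ and on the auxiliary exponent $\sigma$ of Section~\ref{s:loops}. Any other
dependence is indicated.

\section{Notation and useful facts}\label{s:not}

Distances and diameters refer to the sup-norm $|\cdot|$. We write $B(x,r)=x+B_r$, and $\partial K$
for the inner vertex boundary of $K$. Throughout, $c_0=1/(2d)$ and $a=\sqrt{2u}$. The crossing
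numbers of a path $w$, or of a collection $\cL$ of paths, are denoted by $N^w$ and $N^{\cL}$.

\subsection{Random walk and loops}
Let $P_x$ be the law of the simple random walk $S$ from $x$, and $g(x,y)=\sum_nP_x[S_n=y]$. For
finite $K$ and $x\in K$, let $e_K(x)$ be the $P_x$-probability of never returning to $K$, and
$\capa(K)=\sum_xe_K(x)$. We use the following standard estimates freely, see \cite{LL}:
\begin{gather*}
g(0,x)\asymp(1+|x|)^{2-d},\qquad|\nabla g(0,x)|\le C(1+|x|)^{1-d},\qquad \capa(K)\ge c|K|^{1-2/d},\\
P_0[S_n=0]\le Cn^{-d/2},\qquad P_0\big[\diam S[0,n]\ge r\big]\le Ce^{-cr^2/n}.
\end{gather*}
A \emph{loop} $\gamma$ is a closed nearest-neighbor path, of length $|\gamma|\ge2$, modulo cyclic
shifts. The loop measure $\mu$ is the image of the measure giving mass $c_0^k/k$ to each closed
path of length $k$. The loops meeting a finite set have finite mass. We denote by $\cL$ a Poisson
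process of loops with intensity $\mu/2$, independent of the interlacement, and by $\cL_M$ the
collection of its loops of diameter larger than $M$.

For $T\ge2$, let $P_x^T$ be the law of the walk $X$ from $x$ that is killed with probability $1/T$
before each step, and let $\LE(X)$ be its chronological loop-erasure. The next fact is classical,
see \cite[Ch.~9]{LL} and \cite[Ch.~8]{LJ}.

\begin{lemma}\label{L:erase}
Under $P^T_x$ and given $\LE(X)=\xi$, the field $N^X-N^\xi$ is distributed as the crossing numbers
of a Poisson process of loops with intensity
$(1-1/T)^{|\gamma|}1\{\gamma\cap\xi\ne\emptyset\}\,\mu(\gamma)$.
\end{lemma}

\begin{proof}
Given $\xi$, the path $X$ is obtained by inserting at each $\xi_j$ an independent closed path
avoiding $\xi_0,\dots,\xi_{j-1}$, with weight $(1-1/T)c_0$ per step. Let $f_j(t)$ be the total
weight of such paths that return to $\xi_j$ exactly once, with an additional factor $t_e\in[0,1]$
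for each crossing of $e$. The crossing numbers of the $j$-th inserted path have generating function
\[
\frac{1-f_j(1)}{1-f_j(t)}=\exp\Big(\sum_{m\ge1}\frac{f_j(t)^m-f_j(1)^m}{m}\Big).
\]
Here $f_j(t)^m/m$ is the correspondingly weighted $\mu$-mass of the loops that visit $\xi_j$
exactly $m$ times and avoid $\xi_0,\dots,\xi_{j-1}$. Multiplying over $j$ gives the claim.
\end{proof}

Lyons, Peres and Schramm \cite[Lemma~1.2]{LPS} proved that independent transient Markov chains
$X,X'$ with the same transition probabilities and arbitrary starting points satisfy
\begin{equation}\label{e:LPS}
P[\LE(X)\cap X'\neq\emptyset]\ge2^{-8}\,P[X\cap X'\ne\emptyset].
\end{equation}
This covers killed walks: let a walk killed at $x$ escape along a one-way ray attached to $x$.

\subsection{Random interlacements}
The interlacement at level $u$ is a Poisson process with intensity $u\nu_\infty$ on bi-infinite
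trajectories modulo time shift. For finite $K$, the trajectories that hit $K$, viewed from their
first visit onwards, form a Poisson process with intensity $uQ_K$, where $Q_K=\sum_xe_K(x)P_x$.
The $Q_K$-integral of the number of visits to any $y\in K$ equals one. (The lazy walk used in
\cite{DGRST} gives the same sets $\mathcal I^u$ up to a rescaling of $u$.) By R\'ath and
Sapozhnikov \cite[Proposition~1]{RS}, for all $r\ge1$,
\begin{equation}\label{e:RS}
\P\left[\begin{array}{c}\text{any two vertices of }\mathcal I^u\cap B_r\text{ are joined in }B_{2r}\\
\text{by a path of edges with }N^u_e>0\end{array}\right]\ge1-Ce^{-cr^{1/6}}.
\end{equation}

We also use a finite volume version. Let $\Lambda$ be a box centered at the origin. An \emph{arc}
is a nearest-neighbor path $(w_0,\dots,w_k)$, $k\ge2$, whose endpoints lie outside $\Lambda$ and
whose other vertices lie in $\Lambda$. Let $\mathcal A^\Lambda$ be a Poisson process in which each
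arc of length $k$ has intensity $uc_0^k$. From their first visit to $K\subset\Lambda$, the arcs are
walks stopped on leaving $\Lambda$, started at $x\in K$ with intensity
$uP_x[S\text{ leaves }\Lambda\text{ before returning to }K]$. This intensity decreases to $ue_K(x)$
as $\Lambda\uparrow\Z^d$. Hence, using transience,
\begin{equation}\label{e:arcs}
\P[\mathcal A^\Lambda\text{ avoids }K]\le e^{-u\capa(K)},\qquad
\lim_{\Lambda\uparrow\Z^d}d_R\big(N^{\mathcal A^\Lambda},N^u\big)=0\quad\text{for all }R.
\end{equation}

\subsection{Poisson processes}
Two Poisson processes on a countable set, with intensities $\rho$ and $\rho'$, have Hellinger
affinity $\exp(-\frac12\sum(\sqrt\rho-\sqrt{\rho'})^2)$. If $\rho'\ge\rho$, their total variation
distance therefore satisfies
\begin{equation}\label{e:Hell}
d_{\rm TV}^2\le\sum\big(\sqrt{\rho'}-\sqrt\rho\big)^2\le\sum_{\rho'>0}\frac{(\rho'-\rho)^2}{\rho'} .
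\end{equation}
In Section~\ref{s:Harris} we use the Mecke formula, the Margulis--Russo formula, the Fock space
representation of the variance and the FKG inequality for Poisson processes. For these we refer to
\cite[Chs.~4 and 18--20]{LP}.

\section{Local inversion of the isomorphism}\label{s:local}

In \S\ref{s:map} we define $F_M$, together with a non-local variant in finite volume whose law can
be computed exactly. The main result of the section, Proposition~\ref{P:local}, says that the two
agree with high probability. It is reduced in \S\ref{s:red} to a deterministic statement about
cycles and a connectivity estimate, which are proved in \S\ref{s:geo}.

\subsection{The map $F_M$}\label{s:map}
Let $\psi\in\R^{\Z^d}$, and put $\beta_e=c_0|\psi_x\psi_y|$ for $e=\{x,y\}$. Edge sets are added
modulo $2$, and a \emph{cycle} is the edge set of a simple closed circuit. In each of the following
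steps, the choices are independent given the previous steps.
\begin{itemize}
\item[(a)] Declare $e=\{x,y\}$ open with probability $(1-e^{-2\beta_e})1\{\psi_x\psi_y>0\}$. Let
$\omega$ be the set of open edges.
\item[(b)] Toss a fair coin for each cycle in $\omega$ of diameter at most $M$. Let $\eta$ be the
(locally finite) sum of the cycles showing heads.
\item[(c)] Let $n_e$ be a Poisson variable with parameter $\beta_e$, conditioned to be odd if
$e\in\eta$ and even otherwise. Then $n_x=\sum_{e\ni x}n_e$ is even for every $x$.
\item[(d)] Replace each $e$ by $n_e$ labelled copies, and pair the $n_x$ copies at each vertex $x$
uniformly at random. Following the pairings splits the copies into unoriented paths, called
\emph{strands}.
\item[(e)] The output at $e$ is the number of copies of $e$ that do not lie on a closed strand of
diameter at most $M$.
\end{itemize}
Split each $U_x$ into countably many independent uniform variables, and use these for the choices
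attached to the vertices, edges and cycles whose lexicographically smallest vertex is $x$. The
output is then a translation equivariant function $F_M(\psi,U)$. Steps (b) and (e) each look at
distance at most $M+1$, so its range is at most $3M$.

For the finite volume variant, let $\varphi^\Lambda$ be the free field vanishing outside $\Lambda$,
with covariance $g_\Lambda\le g$, and let $\psi^\Lambda=\varphi^\Lambda+a$. Carry out (a)--(e) for
$\psi^\Lambda$ on the edges meeting $\Lambda$, with pairings only at vertices of $\Lambda$, and
with (b) replaced by:
\begin{itemize}
\item[(b$^*$)] Let $\eta$ be uniform on the space $\mathcal Z(\omega)$ of subsets of $\omega$ having
even degree at every vertex of $\Lambda$.
\end{itemize}
Call the output $\cN^\Lambda$. The following lemma combines results of \cite{GJ,We,LW,LST}. We
include the proof to fix the normalization.

\begin{lemma}[$u\ge0$]\label{L:exact}
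In the finite volume construction:
\begin{itemize}
\item[i)] The strands are distributed as $\mathcal A^\Lambda$ together with the loops of an
independent soup $\cL$ that are contained in $\Lambda$, with orientations forgotten.
\item[ii)] Given the strands, the variables $(\psi^\Lambda_x)^2$, $x\in\Lambda$, are independent and
chi-squared with $n_x+1$ degrees of freedom.
\item[iii)] The set $\omega$ has the same law as the set obtained from $\{e:n_e>0\}$ by adding each
edge with probability $1-e^{-\beta_e}$, independently given $(|\psi^\Lambda|,n)$.
\end{itemize}
\end{lemma}

\begin{proof}
The density of $\psi^\Lambda$ is proportional to
$\exp(-\frac12\sum_{x\in\Lambda}\psi_x^2+c_0\sum_{\{x,y\}}\psi_x\psi_y)$. Given
$r=|\psi^\Lambda|$, the signs form an Ising model with couplings $\beta_e$ and plus boundary
condition. Hence, with $p_e=1-e^{-2\beta_e}$, the set $\omega$ has weight
$2^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e)$, where $k(\omega)$ counts the
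clusters contained in $\Lambda$. Since $|\mathcal Z(\omega)|=2^{|\omega|-|\Lambda|+k(\omega)}$, the
pair $(\omega,\eta)$ has weight proportional to
\[
1\{\eta\in\mathcal Z(\omega)\}\prod_{e\in\omega}\frac{p_e}2\prod_{e\notin\omega}(1-p_e).
\]
Now $p_e/(2-p_e)=\tanh\beta_e$. So $\eta$ has weight $\prod_{e\in\eta}\tanh\beta_e$ among even
sets, and given $\eta$ the other edges belong to $\omega$ independently with probability
$\tanh\beta_e$. As $1-\tanh\beta_e=e^{-\beta_e}/\cosh\beta_e$, this proves iii).

It also shows that, given $r$, the field $n$ has weight $\prod_e\beta_e^{n_e}/n_e!$ among fields
with $n_x$ even on $\Lambda$. The sum of these weights is $2^{-|\Lambda|}$ times the Ising
partition function. The joint density of $(r,n)$ is therefore proportional to
\[
a^{n_\partial}\prod_e\frac{c_0^{n_e}}{n_e!}\prod_{x\in\Lambda}r_x^{n_x}e^{-r_x^2/2},
\]
where $n_\partial$ is the number of copies of edges leaving $\Lambda$. This gives ii).

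Integrating over $r_x$ produces a constant times $(n_x-1)!!$, the number of pairings at $x$. So
each choice of $n$ and of the pairings has weight $a^{n_\partial}\prod_ec_0^{n_e}/n_e!$. The orbits
under relabelling of the copies are the multisets of unoriented arcs and loops. If the strand
$\gamma$ occurs $k_\gamma$ times and has $s_\gamma$ symmetries (rotations and reversals), the
stabilizer has order $\prod_\gamma k_\gamma!\,s_\gamma^{k_\gamma}$. Thus the $k_\gamma$ are
independent Poisson variables, with mean $a^2c_0^{|\gamma|}/s_\gamma$ for arcs and
$c_0^{|\gamma|}/s_\gamma$ for loops. An unoriented arc has $2/s_\gamma$ oriented versions, each of
intensity $uc_0^{|\gamma|}$. An unoriented loop corresponds to $2|\gamma|/s_\gamma$ closed paths,
each contributing $c_0^{|\gamma|}/(2|\gamma|)$ to $\mu/2$. Since $a^2=2u$, the means agree and i)
follows.
\end{proof}

\subsection{Reduction to short cycles}\label{s:red}
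We now compare the two constructions.

\begin{proposition}\label{P:local}
For all $u>0$ and $R\ge M\ge100$,
\begin{equation}\label{e:joint}
\limsup_{\Lambda\uparrow\Z^d}\,d_R\big((\varphi^\Lambda,\cN^\Lambda),(\varphi,\cN^{u,M})\big)
\le CR^de^{-cM^{1/6}}.
\end{equation}
Consequently,
\begin{equation}\label{e:withloops}
d_R\big(\cN^{u,M},\,N^u+N^{\cL_M}\big)\le CR^de^{-cM^{1/6}}.
\end{equation}
\end{proposition}

Let $m=\lfloor M/20\rfloor$. Call a vertex $x$ \emph{long} if it is connected in $\omega$ to
$\partial B(x,m)$, and define
\[
\mathcal G(z)=\left\{\begin{array}{c}B(z,m)\text{ contains a long vertex, and any two long vertices}\\
\text{of }B(z,2m)\text{ are joined by an open path in }B(z,6m)\end{array}\right\}.
\]
Let $R_0=R+2M$, let $R_1$ be the multiple of $m$ in $[R_0+10m,R_0+11m)$, and let
$\mathbb L=m\Z^d\cap B_{R_1}$. Assume that $\Lambda\supset B_{R_1+3M}$. Write
$\mathcal Z_M(\omega)\subset\mathcal Z(\omega)$ for the span of the cycles of $\omega$ in $\Lambda$
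of diameter at most $M$.

\begin{lemma}\label{L:cycles}
If $\mathcal G(z)$ occurs for all $z\in\mathbb L$, then $\mathcal Z(\omega)$ and
$\mathcal Z_M(\omega)$ have the same image under restriction to $E(B_{R_0})$.
\end{lemma}

\begin{lemma}\label{L:good}
For every $z$, one has $\limsup_{\Lambda\uparrow\Z^d}\P[\mathcal G(z)^c]\le Ce^{-cm^{1/6}}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:local} (assuming Lemmas~\ref{L:cycles} and~\ref{L:good})]
On any fixed box, $\varphi^\Lambda$ converges to $\varphi$ in total variation. It is therefore
enough to couple $\cN^\Lambda$ with $F_M(\psi^\Lambda,U)$, using the same field and the same
$\omega$. Given these, both (b) and (b$^*$) make $\eta\cap E(B_{R_0})$ a linear image of a uniform
vector over $\Z/2\Z$. It is thus uniform on the image of $\mathcal Z_M(\omega)$ in the first case,
and on the image of $\mathcal Z(\omega)$ in the second.

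By the two lemmas, these images coincide outside an event whose probability is, in the limit, at
most the right-hand side of \eqref{e:joint}. When they do, we let the two versions of $\eta$ agree
on $E(B_{R_0})$, and we use the same randomness in (c) and (d). The outputs then agree on $E(B_R)$,
since (e) only involves edges of $E(B_{R+M+2})$. This proves \eqref{e:joint}.

By Lemma~\ref{L:exact}~i), $\cN^\Lambda$ is distributed as the crossing numbers of
$\mathcal A^\Lambda$ and of the loops of $\cL_M$ inside $\Lambda$. Letting $\Lambda\uparrow\Z^d$
and using \eqref{e:arcs} gives \eqref{e:withloops}.
\end{proof}

\subsection{Geometry of the open set}\label{s:geo}
It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{L:cycles}]
View $\mathbb L$ as a box in a lattice of mesh $m$. For $z\in\mathbb L$ choose a long vertex
$v_z\in B(z,m)$. For each edge $\{z,z'\}$ of $\mathbb L$ choose an open path $\pi(z,z')$ between
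$v_z$ and $v_{z'}$, contained in $B(z,6m)$ or in $B(z',6m)$. Set $\pi(z,z)=\emptyset$, and extend
$\pi$ additively to edge sets of $\mathbb L$.

An even subset of $\omega$ contained in some $B(z,7m)$ is a sum of cycles of diameter at most
$14m\le M$, so it belongs to $\mathcal Z_M(\omega)$. This applies to the image under $\pi$ of each
elementary square of $\mathbb L$. The squares span the cycle space of $\mathbb L$, whence
\begin{equation}\label{e:coarse}
\pi(\Gamma)\in\mathcal Z_M(\omega)\quad\text{for every closed path $\Gamma$ in }\mathbb L .
\end{equation}

Let $\eta\in\mathcal Z(\omega)$. The set $\eta\cap E(B_{R_1})$ is an edge-disjoint union of cycles
and of self-avoiding paths with both endpoints in $\partial B_{R_1}$. It suffices to show that each
of these, say $P=(x_0,\dots,x_k)$, agrees on $E(B_{R_0})$ with an element of
$\mathcal Z_M(\omega)$. This is clear if $P$ avoids $B_{R_0}$ or is a cycle of diameter at most
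$M$. Otherwise $\diam P\ge2m$, so every $x_i$ is long.

Let $z_i=m\lfloor x_i/m\rfloor\in\mathbb L$, rounding coordinatewise. Consecutive $z_i$ are equal
or adjacent. By $\mathcal G(z_i)$ there is an open path $\sigma_i\subset B(z_i,6m)$ from $x_i$ to
$v_{z_i}$. If $P$ is closed we take $\sigma_k=\sigma_0$. Each of the sets
\[
\{x_i,x_{i+1}\}+\sigma_i+\sigma_{i+1}+\pi(z_i,z_{i+1})
\]
is even and lies in $B(z_i,7m)$. Summing over $i$ gives
$P+\sigma_0+\sigma_k+\pi(\Gamma)\in\mathcal Z_M(\omega)$, where $\Gamma=(z_0,\dots,z_k)$.

If $P$ is closed, \eqref{e:coarse} now shows that $P\in\mathcal Z_M(\omega)$. If not, then
$z_0,z_k\in\partial B_{R_1}$, and we join them by a path $\Gamma'$ in
$\mathbb L\cap\partial B_{R_1}$. Applying \eqref{e:coarse} to $\Gamma+\Gamma'$ gives
$P+\sigma_0+\sigma_k+\pi(\Gamma')\in\mathcal Z_M(\omega)$. The last three terms lie within distance
$6m$ of $\partial B_{R_1}$, and so avoid $B_{R_0}$.
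\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:good}]
The event depends on $\omega$ only, so by Lemma~\ref{L:exact} we may generate $\omega$ as follows.
Sample the arcs and the loops independently, and write $n_x=n_x^{\rm arc}+n_x^{\rm loop}$. Let
$r_x^2$ be a sum of two independent chi-squared variables, with $n_x^{\rm loop}+1$ and
$n_x^{\rm arc}$ degrees of freedom. Open $e=\{x,y\}$ if $n_e>0$, or if an independent uniform
variable attached to $e$ is at most $1-e^{-c_0r_xr_y}$.

Let $\omega^0$ be defined from the same variables with the contributions of the arcs omitted. Then
$\omega^0\subset\omega$, and $\omega^0$ is independent of the arcs. The two sets agree on all edges
having no endpoint in the trace $\mathcal I$ of the arcs.

Let $\mathcal K_x$ be the cluster of $x$ in $\omega^0\cap E(B(x,m))$. By independence and
\eqref{e:arcs}, the probability that $|\mathcal K_x|\ge m$ and
$\mathcal K_x\cap\mathcal I=\emptyset$ for some $x\in B(z,2m)$ is at most $Cm^de^{-cm^{1/3}}$.
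Suppose this does not happen, and let $x\in B(z,2m)$ be long. An open path in $B(x,m)$ from $x$ to
$\partial B(x,m)$ either meets $\mathcal I$ or lies in $\mathcal K_x$. In both cases $x$ is joined
in $\omega\cap E(B(z,3m))$ to $\mathcal I$.

Finally, edges crossed by arcs are open, and the vertices of $\mathcal I\cap B(z,m)$ are long. By
\eqref{e:arcs} and \eqref{e:RS}, with limiting probability at least $1-Ce^{-cm^{1/6}}$, the set
$\mathcal I$ meets $B(z,m)$ and any two vertices of $\mathcal I\cap B(z,3m)$ are joined by an open
path in $B(z,6m)$. Together these events imply $\mathcal G(z)$.
\end{proof}

\section{Absorbing the long loops}\label{s:loops}

In view of \eqref{e:withloops}, it remains to show that $\cL_M$ can be hidden inside the
interlacement.

\begin{proposition}\label{P:absorb}
Let $u>0$, $\delta\in(0,1)$ and $R\ge M\ge100$.
\begin{itemize}
\item[i)] One has $d_R(N^u+N^{\cL_M},N^u)\le C(R/M)^{d/2}M^{-\kappa/2+\delta}$.
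\item[ii)] For $\varepsilon=M^{-\kappa+\delta}$, there is a coupling under which
$N^{\cL_M}\le N^\varepsilon$ on $E(B_R)$ with probability at least $1-CR^de^{-M^c}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{T:TV} and~\ref{T:spr} (assuming Proposition~\ref{P:absorb})]
Since $\min(1,x)\le\sqrt x$,
\begin{equation}\label{e:negl}
\min\big(1,CR^de^{-M^c}\big)\le C'(R/M)^{d/2}M^{-1}.
\end{equation}
So Theorem~\ref{T:TV} follows from \eqref{e:withloops} and i). For Theorem~\ref{T:spr}, add an
independent copy of $N^u$ to both sides of the inequality in ii), and concatenate the resulting
coupling with the one given by \eqref{e:withloops}.
\end{proof}

The proof of Proposition~\ref{P:absorb} uses two lemmas. The first exhibits a conditionally
Poissonian family of loops inside the interlacement, and the second shows that its intensity is
large. Both involve a capacity for the loop-erased walk,
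\begin{equation}\label{e:k}
k_T(K)=\frac1T\sum_{x\in\Z^d}P_x^T[\LE(X)\cap K\neq\emptyset].
\end{equation}
This set function is increasing, subadditive and translation invariant. The Green's function $G_T$
of the killed walk satisfies $\sum_xG_T(x,y)=T$, so $k_T(K)\le|K|$. Throughout this section,
$\sigma\in(0,1/20]$ is a small exponent, to be fixed in terms of $d$ and $\delta$.

\begin{lemma}\label{L:skeleton}
Let $v>0$, $T\ge2$ and $R\ge1$. Let $\mathcal C$ be a finite set of loops of length at most $T$ and
diameter at most $T^{1/2+\sigma}$. One can construct $N^v$ together with a $\sigma$-field
$\mathcal S$ such that:
\begin{itemize}
\item[i)] On $E(B_R)$, the field $N^v$ is the sum of an $\mathcal S$-measurable field and of the
crossing numbers of a process of loops which, given $\mathcal S$, is Poisson with some intensity
$\rho$.
\item[ii)] For $\gamma\in\mathcal C$ one has $\rho(\gamma)\ge\frac14m(\gamma)\mu(\gamma)$, where
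$m(\gamma)$ is an $\mathcal S$-measurable Poisson variable with mean at least
$cvT^{-2\sigma}k_T(\gamma)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{L:hit}
For $T\ge2$, one has $P_0\big[k_T(S[0,T/2])<T^{\kappa/2-2\sigma}\big]\le Ce^{-T^{\sigma/5}}$.
\end{lemma}

\subsection{Proof of Proposition~\ref{P:absorb}}
Let $T_j=2^jM^{2-\sigma}$ for $j\ge0$. For $j\ge1$, let $\mathcal C_j$ be the set of loops $\gamma$
that meet $B_R$ and satisfy
\[
T_j/2<|\gamma|\le T_j,\qquad M<\diam\gamma\le T_j^{1/2+\sigma},\qquad
k_{T_j}(\gamma)\ge T_j^{\kappa/2-2\sigma}.
\]
Summing over the starting point and the length of a closed path, we find
\begin{equation}\label{e:mass}
\mu(\mathcal C_j)\le C\big(R+T_j^{1/2+\sigma}\big)^dT_j^{-d/2}\le C(R/M)^dT_j^{d\sigma}.
\end{equation}
Call a loop \emph{exceptional} if it meets $B_R$, has diameter larger than $M$, and lies in no
$\mathcal C_j$. We bound the mass of these loops in the same way, now dropping the requirement that
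the path be closed. By Lemma~\ref{L:hit} and the Gaussian tail of the diameter, it is at most
\begin{equation}\label{e:exc}
C(R+T_0)^d\,T_0\,e^{-cM^\sigma}+C\sum_{j\ge1}(R+T_j)^de^{-T_j^{\sigma/5}}\le CR^de^{-M^c}.
\end{equation}
This also bounds the probability that $\cL$ contains an exceptional loop. It therefore remains to
deal with the independent processes $\cL^{(j)}=\cL\cap\mathcal C_j$.

Take $v=u$ for i) and $v=\varepsilon$ for ii), and put $v_j=v/(2j^2)$. Write $N^v$ as a sum of
independent fields $N^{(j)}$ with the laws of $N^{v_j}$, $j\ge1$, and of an independent remainder.
Apply Lemma~\ref{L:skeleton} to $N^{(j)}$ with $T=T_j$ and $\mathcal C=\mathcal C_j$. For
$\gamma\in\mathcal C_j$, the Poisson variable $m(\gamma)$ has mean at least
\[
b_j=cvj^{-2}T_j^{\kappa/2-4\sigma}.
\]

We first show i). Given $\mathcal S$, adding $\cL^{(j)}$ raises the intensity $\rho$ by $\mu/2$ on
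$\mathcal C_j$. Since $\rho+\mu/2\ge(m+2)\mu/4$ there, \eqref{e:Hell} and Jensen's inequality yield
\[
d_R\big(N^{(j)}+N^{\cL^{(j)}},N^{(j)}\big)^2
\le\sum_{\gamma\in\mathcal C_j}\mu(\gamma)\,\E\Big[\frac1{m(\gamma)+2}\Big]
\le\frac{\mu(\mathcal C_j)}{b_j}.
\]
Total variation is subadditive over independent summands. By \eqref{e:mass}, the contribution of
all the $\cL^{(j)}$ is thus at most
\[
C(R/M)^{d/2}\sum_{j\ge1}j\,T_j^{-\kappa/4+(d+4)\sigma/2}\le C(R/M)^{d/2}M^{-\kappa/2+\delta},
\]
provided $\sigma$ is small enough. Together with \eqref{e:exc} and \eqref{e:negl}, this proves i).

We now show ii). Take $\sigma\le\delta/11$. Since $T_j^{\kappa/2}\ge2^{j/2}M^{\kappa-\sigma}$ and
$T_j^{5\sigma}\le2^{j/4}M^{10\sigma}$, we have $b_j\ge cT_j^\sigma$. Given $\mathcal S$, construct
$\cL^{(j)}$ as follows. If $m(\gamma)\ge2$, then $\rho(\gamma)\ge\mu(\gamma)/2$, and we obtain the
copies of $\gamma$ by thinning those contained in $N^{(j)}$. If $m(\gamma)\le1$, we sample them
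independently. The resulting process has the correct law. Moreover, $N^{\cL^{(j)}}\le N^{(j)}$ on
$E(B_R)$ unless a loop of the second kind appears, which has probability at most
$C\mu(\mathcal C_j)e^{-b_j/2}$. Summing over $j$ and adding \eqref{e:exc} gives ii). \qed

\subsection{The skeleton}
We now give the proof of Lemma~\ref{L:skeleton}.

\begin{proof}[Proof of Lemma~\ref{L:skeleton}]
Let $K\supset B_R$ be a large box, and realize $N^v$ on $E(B_R)$ by a Poisson process of walks with
intensity $vQ_K$. Mark each step of each walk independently with probability $1/T$. Deleting the
marked steps cuts a walk into \emph{pieces}. Given the past, each piece is a killed walk, and each
piece but the first starts at a uniform neighbor of the endpoint of the previous one.

Let $\mathcal S$ record, for each walk, the sequence of its marked steps and of the loop-erasures
of its pieces. A piece has the same endpoints as its loop-erasure, so the pieces are conditionally
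independent given $\mathcal S$. Lemma~\ref{L:erase} then gives i), with
\[
\rho(\gamma)=(1-1/T)^{|\gamma|}\,\mu(\gamma)\cdot\#\{\text{loop-erased pieces meeting }\gamma\}.
\]
Let $m(\gamma)$ be the number of walks having at least one loop-erased piece that meets $\gamma$.
As $(1-1/T)^T\ge\frac14$, we have $\rho\ge\frac14m\mu$ on $\mathcal C$. Furthermore $m(\gamma)$ is
Poisson with mean $vQ_K[Z\ge1]$, where $Z$ counts the loop-erased pieces of a single walk that meet
$\gamma$.

We bound $Q_K[Z\ge1]$ by the second moment method. If $y\in K\setminus\partial K$, the
$Q_K$-integral of the number of marked steps arriving at $y$ is $1/T$. Since $\mathcal C$ is
finite, we may therefore choose $K$ so large that $Q_K[Z]\ge k_T(\gamma)/2$ for all
$\gamma\in\mathcal C$. A killed walk from $y$ meets $\gamma$ with probability at most
$Ce^{-c\,\mathrm{dist}(y,\gamma)/\sqrt T}$. Hence, given the walk up to the end of any piece, the
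expected number of later pieces meeting $\gamma$ is at most
\[
1+\frac CT\sup_x\sum_yg(x,y)\,e^{-c\,\mathrm{dist}(y,\gamma)/\sqrt T}\le CT^{2\sigma},
\]
where we used $\diam\gamma\le T^{1/2+\sigma}$. It follows that $Q_K[Z^2]\le CT^{2\sigma}Q_K[Z]$,
and so $Q_K[Z\ge1]\ge Q_K[Z]^2/Q_K[Z^2]\ge cT^{-2\sigma}k_T(\gamma)$.
\end{proof}

\subsection{Hitting estimate}
Finally we prove Lemma~\ref{L:hit}.

\begin{proof}[Proof of Lemma~\ref{L:hit}]
We may assume that $T$ is large. Let $X$ and $X'$ be independent killed walks from $x$ and $0$, and
let $I=\#\{(s,t):X_s=X'_t\}$. The expected product of the numbers of visits of $X$ to $y$ and to
$z$ is at most $(G_T(x,y)+G_T(x,z))G_T(y,z)$, and likewise for $X'$. Therefore
\[
\sum_xE[I]=T^2,\qquad\sum_xE[I^2]\le4T^2\sum_zG_T(0,z)^2 .
\]
Moreover,
$\sum_zG_T(0,z)^2=\sum_n(n+1)(1-1/T)^nP_0[S_n=0]\le CT^{1-\kappa/2}\log T$. By the Cauchy--Schwarz
inequality and \eqref{e:LPS},
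\[
E[k_T(X')]\ge\frac{2^{-8}}T\sum_xP[I>0]\ge\frac{cT^{\kappa/2}}{\log T}.
\]
Let $\ell=\lfloor T^{1-\sigma}\rfloor$ and $W=k_T(S[0,\ell])$. Cutting $X'$ into segments of length
$\ell$ and using subadditivity gives $E[k_T(X')]\le(1+T/\ell)E[W]$. Thus
\begin{equation}\label{e:meanW}
E[W]\ge\frac{cT^{\kappa/2-\sigma}}{\log T}\ge4\,T^{\kappa/2-2\sigma}.
\end{equation}
We claim that
\begin{equation}\label{e:PW}
P_0\big[W\ge T^{\kappa/2-2\sigma}\big]\ge\frac{cT^{-3\sigma/4}}{\log T}.
\end{equation}
For $d\ge4$ this follows from \eqref{e:meanW} and $W\le\ell+1$. For $d=3$, let
$r=T^{1/2-\sigma/4}$. As $r^2\le T$, a killed walk started in $B_r$ spends an expected time at
least $cr^2$ in $B_{2r}$. The strong Markov property gives
$cr^2\sum_xP^T_x[X\cap B_r\ne\emptyset]\le T|B_{2r}|$, whence $k_T(B_r)\le Cr$. So $W\le Cr$ unless
$S[0,\ell]$ leaves $B_r$. The latter event contributes at most $C\ell e^{-cT^{\sigma/2}}$ to
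$E[W]$. By \eqref{e:meanW}, the left-hand side of \eqref{e:PW} is then at least $cE[W]/r$, which
proves the claim.

The set $S[0,T/2]$ contains translates of at least $cT^\sigma$ independent copies of $S[0,\ell]$.
By \eqref{e:PW} and monotonicity of $k_T$, the probability in the lemma is at most
$\exp(-cT^{\sigma/4}/\log T)$.
\end{proof}

\section{The extended Harris criterion}\label{s:Harris}

This section is devoted to Theorem~\ref{T:Harris}. The key step, Proposition~\ref{P:modes}, bounds
the dependence between a box and its surroundings in terms of finitely many averages of the
occupation field. It holds for arbitrary events and is proved in the Gaussian model. Monotonicity
enters only afterwards, on the interlacement side.

Fix $1<\lambda_1<\lambda_2<\lambda_3<\lambda$ and let $D=B_{\lambda_3R}$. Let $s>0$ be small, and
partition $\Z^d$ into cubes of side $\lfloor sR\rfloor$. Let $\mathcal Q$ be the family of cubes
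that meet the outer boundary of $D$. There are at most $C(s)$ of them, and for small $s$ they lie
in $B_{\lambda R-1}$. For a field $N$ on edges and any cube $Q$ of the partition, put
\[
V_x(N)=\frac12\sum_{e\ni x}N_e,\qquad
Y_Q(N)=\frac{R^{(d-2)/2}}{|Q|}\sum_{x\in Q}\big(V_x(N)-u\big),\qquad Y=(Y_Q)_{Q\in\mathcal Q}.
\]
Thus $V_x(N^u)$ is the number of visits to $x$, which has mean $u$.

\begin{proposition}\label{P:modes}
Let $A_R$ be arbitrary events depending on $E(B_R)$. There are functions
$\Gamma_R:\R^{\mathcal Q}\to[0,1]$ with $|\Gamma_R(z)-\Gamma_R(z')|\le C_1\max_Q|z_Q-z'_Q|$ such
that, as $R\to\infty$ with $s$ fixed,
\begin{equation}\label{e:modes}
\alpha_R(u)^2\le\Cov\big(1_{A_R}(N^u),\Gamma_R(Y(N^u))\big)+Cs^{1/4}+o(1).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{T:Harris} (assuming Proposition~\ref{P:modes})}
Passing to complements, we may assume that $A_R$ is increasing. We omit the argument $N^u$. For a
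trajectory $w$, let $\pi(w)=\P[N^u\notin A_R,\,N^u+N^w\in A_R]$. The Margulis--Russo formula and
the first term of the Fock space expansion of $\Var(1_{A_R})$ give
\begin{equation}\label{e:Russo}
p_R'(u)=\int\pi\,d\nu_\infty,\qquad u\int\pi^2\,d\nu_\infty\le1 .
\end{equation}
In particular $p'_R(u)^2\le\capa(B_R)/u$. For a cube $Q$, let $\tau(w)$ be the time spent by $w$ in
$Q$, and let $y(w)=R^{(d-2)/2}\tau(w)/|Q|$. By the Mecke formula,
\begin{equation}\label{e:Mecke}
\Cov(1_{A_R},Y_Q)=u\int\pi y\,d\nu_\infty .
\end{equation}
The Markov property gives $\int\tau^kd\nu_\infty\le k!\,|Q|\,(CR^2)^{k-1}$. Hence
\begin{equation}\label{e:mom}
\E[Y_Q^2]=u\int y^2d\nu_\infty\le C(s),\qquad\int y^3d\nu_\infty\le C(s)R^{-(d-2)/2}.
\end{equation}

Suppose first that $R^{-(d-2)/2}p_R'(u)\to0$. Split the integral in \eqref{e:Mecke} according to
whether $y\le tR^{-(d-2)/2}$, and apply the Cauchy--Schwarz inequality to the part where $y$ is
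larger. By \eqref{e:Russo} and \eqref{e:mom},
\[
0\le\Cov(1_{A_R},Y_Q)\le utR^{-(d-2)/2}p_R'(u)+C(s)\,t^{-1/2}\qquad\text{for all }t>0.
\]
So $\Cov(1_{A_R},Y_Q)\to0$, uniformly in $Q$. The function
$z\mapsto C_1\sum_Qz_Q-\Gamma_R(z)$ is increasing in each coordinate. As in Newman's argument
\cite{Ne}, the FKG inequality gives
\[
\Cov\big(1_{A_R},\Gamma_R(Y)\big)\le C_1\sum_{Q\in\mathcal Q}\Cov(1_{A_R},Y_Q)\longrightarrow0 .
\]
By \eqref{e:modes}, $\limsup_R\alpha_R(u)^2\le Cs^{1/4}$. Letting $s\downarrow0$ shows that
$\alpha_R(u)\to0$.

For the converse, fix a small $s$ and a cube $Q$ that lies, together with its neighboring vertices,
in $B_{\lambda'R}\setminus B_{\lambda R}$. The value $\pi(w)$ is determined by $w$ up to its last
visit to $B_R$. Given that part, the remainder of $w$ is a walk conditioned to avoid $B_R$, and it
passes through $\partial B_{\lambda_1R}$. From any point $z$ of this set, its expected time in $Q$
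is at least $E_z[\tau;\,S\text{ never hits }B_R]\ge c(s)R^2$, by the invariance principle and
transience. Thus \eqref{e:Russo} and \eqref{e:Mecke} give
\[
\Cov(1_{A_R},Y_Q)\ge c(s)R^{-(d-2)/2}p_R'(u).
\]
On the other hand, by \eqref{e:mom} and Chebyshev's inequality, for all $t>0$,
\[
\Cov(1_{A_R},Y_Q)=\int_\R\Cov\big(1_{A_R},1\{Y_Q>x\}\big)\,dx\le2t\,\alpha_R(u)+\frac{C(s)}t .
\]
Hence $R^{-(d-2)/2}p_R'(u)\le C(s)\,\alpha_R(u)^{1/2}$, which completes the proof. \qed

\subsection{Proof of Proposition~\ref{P:modes}}
Let $M=\lfloor R^{1-1/(4d)}\rfloor$ and $\cN=\cN^{u,M}$. Theorem~\ref{T:TV} gives
$d_{\lambda'R}(N^u,\cN)\to0$, so it is enough to prove \eqref{e:modes} with $\cN$ in place of
$N^u$ on both sides. We first identify $Y(\cN)$ with the Gaussian vector
\[
Z=(Z_Q)_{Q\in\mathcal Q},\qquad Z_Q=\frac{aR^{(d-2)/2}}{|Q|}\sum_{x\in Q}\varphi_x .
\]

\begin{lemma}\label{L:ident}
As $R\to\infty$ with $s$ fixed, $\max_{Q\in\mathcal Q}|Y_Q(\cN)-Z_Q|\to0$ in probability.
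\end{lemma}

\begin{proof}
By \eqref{e:joint} it suffices to treat the pair $(\varphi^\Lambda,\cN^\Lambda)$, with bounds
uniform in $\Lambda$. Let $V_x^{\rm all}$ and $V_x^{\rm long}$ count the visits to $x$ by all
closed strands and by those of diameter larger than $M$. Then
$V_x(\cN^\Lambda)=n_x/2-V_x^{\rm all}+V_x^{\rm long}$.

By Lemma~\ref{L:exact}~ii), $(\varphi^\Lambda_x+a)^2=n_x+1+\zeta_x$, where the $\zeta_x$ are
centered and uncorrelated, with bounded variance. The same lemma at $u=0$ shows that
$V^{\rm all}$ is distributed as a conditional expectation of the field
$((\varphi^\Lambda)^2-1)/2$. Therefore $\E[V^{\rm all}_x]=(g_\Lambda(x,x)-1)/2$, and
\[
4\Var\Big(\sum_{x\in Q}V_x^{\rm all}\Big)\le\Var\Big(\sum_{x\in Q}(\varphi_x^\Lambda)^2\Big)
\le2\sum_{x,y\in Q}g(x,y)^2\le CR^{d+1}.
\]
A loop through $x$ of diameter larger than $M$ leaves $B(x,M/2)$, so
$\E[V_x^{\rm long}]\le CM^{2-d}$. Finally, as $a^2=2u$,
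\[
V_x(\cN^\Lambda)-u-a\varphi_x^\Lambda
=\tfrac12\big((\varphi_x^\Lambda)^2-g_\Lambda(x,x)\big)-\tfrac12\zeta_x
-\big(V_x^{\rm all}-\E[V_x^{\rm all}]\big)+V_x^{\rm long}.
\]
It follows that $\E|Y_Q-Z_Q|\le C(s)R^{-1/2}+CR^{(d-2)/2}M^{2-d}$ for the finite volume pair, and
this tends to zero.
\end{proof}

For large $R$, the event $\{\cN\in A_R\}$ depends only on $(\varphi,U)$ in $B_{\lambda_1R}$. The
events $\{\cN\in A'\}$ entering the definition of $\alpha_R$ depend only on $(\varphi,U)$ outside
$D$. Let $Hb$ denote the harmonic extension to $D$ of a function $b$ on its outer boundary, and
define
\[
G(b)=\P\big[F_M(\varphi^D+Hb+a,U)\in A_R\big].
\]
By the Markov property of the free field, $G(\varphi)$ is the conditional probability of
$\{\cN\in A_R\}$ given $(\varphi,U)$ outside $D$. Consequently, for every $A'$,
\begin{equation}\label{e:varG}
\Cov\big(1_{A_R}(\cN),1_{A'}(\cN)\big)^2\le\Var(G(\varphi))=\Cov\big(1_{A_R}(\cN),G(\varphi)\big).
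\end{equation}

Next we show that $G$ is Lipschitz. Let $h=H(b-b')$, and let $\vartheta$ be a $C/R$-Lipschitz
cutoff, equal to $1$ on $B_{\lambda_1R}$ and to $0$ outside $B_{\lambda_2R-1}$. Since $h$ is
harmonic, the Dirichlet energy of $\vartheta h$ is
\[
c_0\sum_{\{x,y\}}(\vartheta_xh_x-\vartheta_yh_y)^2=c_0\sum_{\{x,y\}}h_xh_y(\vartheta_x-\vartheta_y)^2 .
\]
The total variation distance between $\varphi^D$ and $\varphi^D+\vartheta h$ is at most the square
root of this energy. Hence
\begin{equation}\label{e:Lip}
|G(b)-G(b')|\le\frac CR\Big(\sum_{x\in B_{\lambda_2R}}H(b-b')(x)^2\Big)^{1/2}.
\end{equation}
For $z\in\R^{\mathcal Q}$, let $b^z$ equal $z_Q/(aR^{(d-2)/2})$ on $Q$, and set
$\Gamma_R(z)=G(b^z)$. By \eqref{e:Lip} and the maximum principle, $\Gamma_R$ has the required
Lipschitz property.

We claim that
\begin{equation}\label{e:approx}
\E\big|G(\varphi)-\Gamma_R(Z)\big|\le Cs^{1/4}.
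\end{equation}
Fix $x\in B_{\lambda_2R}$. Let $y$ be the exit point from $D$ of a walk started at $x$, let
$\bar y$ be uniform in the cube containing $y$, and let $(y',\bar y')$ be an independent copy of
$(y,\bar y)$. Then
\[
\E\big[H(\varphi-b^Z)(x)^2\big]=E\big[g(y,y')-g(y,\bar y')-g(\bar y,y')+g(\bar y,\bar y')\big].
\]
Comparison with a half-space shows that $y$ takes any given value with probability at most
$CR^{1-d}$. Thus $E[g(y,y');\,|y-y'|\le t]\le CtR^{1-d}$ for $t\ge1$. When $|y-y'|>\sqrt sR$, the
gradient estimate for $g$ bounds the expression in brackets by $C\sqrt s\,g(y,y')$. When
$|y-y'|\le\sqrt sR$, its conditional expectation given $y,y'$ is at most $Cg(y,y')$. Both cases
contribute at most $C\sqrt sR^{2-d}$. Inserting this into \eqref{e:Lip} proves \eqref{e:approx}.

By \eqref{e:approx} and Lemma~\ref{L:ident}, we may replace $G(\varphi)$ by $\Gamma_R(Y(\cN))$ on
the right-hand side of \eqref{e:varG}, at a cost of $Cs^{1/4}+o(1)$. Taking the supremum over $A'$
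gives \eqref{e:modes}. \qed

\begin{remark}\label{R:nec}
Some long range field is needed in Theorem~\ref{T:TV}. Let $Q,Q'\subset B_{R-1}$ be cubes of the
partition at distance of order $R$. Since $\Cov(V_x(N^u),V_y(N^u))=2ug(x,y)$ for $x\ne y$, the
variables $Y_Q(N^u)$ and $Y_{Q'}(N^u)$ have covariance at least $c$. By the bound on the moments of
$\tau$ above, their fourth moments are at most $C(s)$. Their joint law is therefore at total
variation distance at least $c(s)$ from every product law. In particular, no field on edges with
range of dependence $o(R)$ can be within $o(1)$ of $N^u$ on $E(B_R)$.
\end{remark}

\end{document}
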